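\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{corollarymain}[theoremalph]{Corollary}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem*{Claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}

\begin{document}

\title{On the density of physical measures}
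\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that on every closed manifold the diffeomorphisms with a physical measure are dense in the $C^1$ topology. This is the existence part of a conjecture of Palis, with no assumption on dominated splittings or homoclinic tangencies. The measure is carried by a sink, or it is an SRB measure on a horseshoe whose stable set has positive volume. The main step is to make a single smooth diffeomorphism imitate a random perturbation. This produces hyperbolic measures that almost satisfy Pesin's entropy formula.
\end{abstract}

\tableofcontents

\section{Introduction}

The theory of Sinai, Ruelle and Bowen describes the statistics of almost every orbit near a smooth uniformly hyperbolic attractor \cite{Sin72,Rue76,Bow75,BoR75}. Palis proposed that a dense set of diffeomorphisms should admit a similar description: there should be finitely many physical measures, with basins covering almost all of the manifold \cite{Pal00,Pal05}. The first question raised by this program is whether a dense set of diffeomorphisms has any physical measure at all. We answer it in the $C^1$ topology.

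Throughout, $M$ is a closed Riemannian manifold of dimension $d$. The Lyapunov exponents of an ergodic measure $\mu$ are $\lambda_1(\mu)\ge\dots\ge\lambda_d(\mu)$, and $\mu$ is \emph{hyperbolic} if none of them vanishes. A \emph{sink} is a hyperbolic attracting periodic orbit. A \emph{horseshoe} is a transitive, locally maximal, hyperbolic Cantor set.

\begin{Definition}
An invariant probability $\mu$ of a $C^1$ diffeomorphism $f$ is \emph{physical} if $\frac1n\sum_{j<n}\delta_{f^jx}\to\mu$ for a set of points $x$ of positive volume. An ergodic measure satisfies \emph{Pesin's entropy formula} if $h_\mu(f)=\sum_i\lambda_i^+(\mu)$. It is an \emph{SRB measure} if moreover $h_\mu(f)>0$. An \emph{SRB horseshoe} is a horseshoe carrying an ergodic SRB measure which is physical and has absolutely continuous conditional measures on unstable manifolds.
\end{Definition}

Cao, Mi and Yang \cite{CMY} proved that every diffeomorphism is $C^1$-approximated by one that has a homoclinic tangency, or is essentially Morse-Smale, or has an SRB measure. Here \emph{essentially Morse-Smale} means that the basins of finitely many sinks have dense union. Their theorem gives no information in the open sets where tangencies are dense, and the measure it provides need not be physical. Our main theorem has neither restriction.

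\begin{theoremalph}\label{A}
Every $f\in\Diff^1(M)$ is accumulated by diffeomorphisms with a sink or by diffeomorphisms with an SRB horseshoe. In particular, the diffeomorphisms with an ergodic hyperbolic physical measure satisfying Pesin's entropy formula are dense in $\Diff^1(M)$.
\end{theoremalph}

Thus the tangency alternative can be deleted from \cite[Corollary B]{CMY}. The trichotomy of \cite{CMY} takes the following form.

\begin{corollarymain}\label{B}
The union of the following three classes is dense in $\Diff^1(M)$:
\begin{itemize}
\item[---] diffeomorphisms with infinitely many sinks;
\item[---] essentially Morse-Smale diffeomorphisms;
\item[---] diffeomorphisms with a physical SRB measure.
\end{itemize}
\end{corollarymain}

Both results follow from a statement about attracting sets. A non-empty open set $U$ is a \emph{trapping region} if $f(\overline U)\subset U$. No invariant splitting is assumed over $U$.

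\begin{theoremalph}\label{C}
Let $U$ be a trapping region of $f\in\Diff^1(M)$. Then $f$ is accumulated by diffeomorphisms that have a sink or an SRB horseshoe in $U$.
\end{theoremalph}

Two limitations should be stated. We prove neither the finiteness part nor the full-volume part of Palis' conjecture. Also, the diffeomorphisms with an SRB horseshoe are only $C^1$, as they must be: the stable set of a horseshoe of a $C^2$ diffeomorphism has zero volume \cite{BoR75}. What we obtain among $C^\infty$ diffeomorphisms is a hyperbolic measure satisfying Pesin's formula up to an arbitrarily small error (Theorem~\ref{almost}).

Most existence theorems for SRB or physical measures assume some hyperbolicity. For partially hyperbolic attractors see \cite{CoY05,CMY,CYZ20,Bur24a} and, most recently, \cite{CaM26}. For $C^1$-generic hyperbolic attractors see \cite{Qiu11}. Without domination, Burguet \cite{Bur24b} and Ben Ovadia and Burguet \cite{BOB25} construct SRB measures of smooth diffeomorphisms from assumptions on the Lyapunov exponents of a set of positive volume. Horseshoes of positive measure go back to Bowen \cite{Bow75b}. They were placed inside Anosov diffeomorphisms of the two-torus by Robinson and Young \cite{RoY80}, and Bonatti, Minkov, Okunev and Shilin \cite{BMOS18} found such an example in which a horseshoe attracts almost every point. These constructions start from a given uniformly hyperbolic model. Here the hyperbolic set has to be created, and its unstable dimension is arbitrary.

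The proof of Theorem~\ref{C} has two steps. If no sink can be created, then short segments are stretched. We place small random bumps far apart from each other, and show that for one choice of the bumps a long segment samples them as if they were independent noise. Keeping only the well-behaved part of the segment costs $O(\log N)$ in entropy every $N$ iterates. A lemma on medians allows us to exclude zero exponents at the same cost. Random perturbations were used to find SRB measures in \cite{CoY05,CMY}, through the zero-noise limit. We take no such limit, and this is why no continuity of entropy or exponents is needed.

In the second step we remove the remaining error in Pesin's formula. We start from the affine horseshoes of Avila, Crovisier and Wilkinson \cite{ACW21}. Random translations, as in \cite{MoY01,ACW21}, make the branches cover an open set with high multiplicity. We then shrink the gaps of the horseshoe along the strongest direction. This extends Bowen's construction to branches with overlapping projections. The idea of moving volume by a $C^1$ perturbation in a single direction appears in \cite{AvB06}.

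\section{Reduction to two perturbation theorems}

The case $d=1$ follows from the density of Morse-Smale diffeomorphisms, so we assume $d\ge2$. The \emph{defect} of an ergodic measure is
$$\df(\mu)=\sum_i\lambda_i^+(\mu)-h_\mu(f).$$
It is non-negative by Ruelle's inequality.

A \emph{perturbation of size $\varepsilon$} of $g$ is a diffeomorphism $g\circ h$ with $\|Dh-\Id\|\le\varepsilon$. In all our constructions $h$ can be taken as $C^0$-close to the identity as we wish. So the $C^1$ distance to $g$ is at most a multiple of $\varepsilon$ depending only on $\|Dg^{\pm1}\|$, and the size is not affected by a conformal change of the metric.

\begin{Theorem}\label{almost}
Let $f$ be a $C^\infty$ diffeomorphism whose periodic orbits are all hyperbolic, and let $U$ be a trapping region. Assume that there is $\lambda>0$ such that $\lambda_1(\mu)>3\lambda$ for every ergodic measure in $U$. Then, for every $\eta>0$, $f$ is $C^1$-accumulated by $C^\infty$ diffeomorphisms that have an ergodic hyperbolic measure in $U$ with defect less than $\eta$.
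\end{Theorem}

\begin{Theorem}\label{fatten}
Given $A>1$ and $\lambda,\varepsilon>0$, there is $\eta>0$ with the following property. Let $f$ be a $C^2$ diffeomorphism with $\|Df^{\pm1}\|<A$. Let $\mu$ be an ergodic hyperbolic measure with $\lambda_1(\mu)\ge\lambda$ and $\df(\mu)<\eta$, and let $V$ be a neighborhood of $\supp\mu$. Then some diffeomorphism $\varepsilon$-close to $f$ in $\Diff^1(M)$ has an SRB horseshoe in $V$.
\end{Theorem}

Theorem~\ref{almost} is proved in Section~\ref{S:random}, and Theorem~\ref{fatten} in Sections~\ref{S:towers} and~\ref{S:fat}.

\begin{proof}[Proof of Theorem~\ref{C}]
We may assume that $f$ has a neighborhood $\cU$ in which every diffeomorphism has $U$ as a trapping region and has no sink in $U$. Franks' lemma \cite{Fra71} gives a smaller open neighborhood $\cU_0$ and $\lambda>0$ such that the derivative of any $g\in\cU_0$ along a periodic orbit can be multiplied by $e^{-4\lambda}$ without leaving $\cU$. Hence every periodic orbit in $U$ of every $g\in\cU_0$ has top exponent at least $4\lambda$.

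By Ma\~n\'e's ergodic closing lemma \cite{Man82}, an ergodic measure $\mu$ of $g\in\cU_0$ is a limit of periodic measures of diffeomorphisms $g_n\to g$. The top exponent is upper semicontinuous, so $\lambda_1(\mu)>3\lambda$ whenever $\mu$ is supported in $U$.

Fix $A>\|Df^{\pm1}\|$ and $\varepsilon>0$, and let $\eta$ be given by Theorem~\ref{fatten}. Take a $C^\infty$ Kupka-Smale diffeomorphism in $\cU_0$ close to $f$. Theorem~\ref{almost} gives a nearby $C^\infty$ diffeomorphism in $\cU_0$ with an ergodic hyperbolic measure in $U$ of defect less than $\eta$. Its top exponent exceeds $\lambda$, so Theorem~\ref{fatten} applies with $V=U$.
\end{proof}

\begin{proof}[Proofs of Theorem~\ref{A} and Corollary~\ref{B}]
Theorem~\ref{A} is the case $U=M$.

For the corollary, the number of sinks is lower semicontinuous on $\Diff^1(M)$, so we may assume that $f$ is a continuity point. We may also assume that, for a residual set of points $x$, the set $\omega(x)$ has a basis of trapping neighborhoods \cite{BoC04}. Suppose that $f$ has finitely many sinks and is not essentially Morse-Smale. Then some such $x$ is not in the basin of a sink, so there is a trapping region $U\supset\omega(x)$ whose closure contains no sink. The sinks of nearby diffeomorphisms are the continuations of those of $f$, and they avoid $U$. Theorem~\ref{C} now gives SRB horseshoes.
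\end{proof}

\section{Random perturbations and measures of small defect}\label{S:random}

Fix $f,U,\lambda$ as in Theorem~\ref{almost}, and a size $\varepsilon>0$. We shall choose, in this order, constants $r,\kappa,\theta,q$ depending on $\varepsilon$ and $d$, an integer $t_1$, an integer $N$, and a scale $\delta$. In this section $C$ and $c$ denote positive constants independent of $t_1,N,\delta$, while $C'$ may also depend on $t_1$. The notation $o(1)$ refers to $\delta\to0$ with $N$ fixed.

\subsection{Times, frames and moves}

The following lemma is proved in Appendix~\ref{App:metric}.

\begin{Lemma}\label{metric}
There is $A>1$ such that, for every $N$, some smooth metric conformal to the given one satisfies $\|Df(x)^{\pm1}\|\le A$ and $\|Df^t(x)\|\ge e^{2\lambda t}$ for all $x\in\overline U$ and $1\le t\le N$.
\end{Lemma}

We use this metric for the rest of the section. For $x\in\overline U$, let $\tau=\tau(x)$ maximize $e^{-\lambda t}\|Df^t(x)\|$ over $0\le t\le N$. Then
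\begin{equation}\label{tau}
\frac{\lambda N}{\log A}\le\tau\le N,\qquad \|Df^t(x)\|\le e^{-\lambda(\tau-t)}\|Df^\tau(x)\|\quad(0\le t\le\tau).
\end{equation}

A \emph{frame} is an orthonormal basis $F=(F_1,\dots,F_d)$. Given a linear isomorphism $L$, write $LF=F'T$, where $F'$ is a frame and $T$ is upper triangular with positive diagonal. Put $L\cdot F=F'$ and $w_i(L,F)=\log T_{ii}$. Then
$$w_i(L'L,F)=w_i(L',L\cdot F)+w_i(L,F).$$

A \emph{framed point} is a pair $(y,F)$, with $F$ a frame of $T_yM$. We write $y+v$ for $\exp_yv$. Frames at nearby points are identified by parallel transport, and the distance between nearby framed points is $\max\{d(y,y')/\delta,\|F-F'\|\}$. On sets of diameter $e^{O(N)}\delta$, in exponential charts rescaled by $1/\delta$, the maps $f^t$ with $|t|\le 2N$ and the changes of chart are $o(1)$-close to affine maps in the $C^1$ sense. The inequalities below leave room for these errors.

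A \emph{move} is a pair $(v,L)$ with $|v|\le10r$ and $\|L-\Id\|\le10r$. Choose $r<1/100$ so small that, for every move, the map $p\mapsto Lp+v$ on $\overline B(0,1/2)$ extends to a diffeomorphism of the unit ball which is the identity near the boundary and has derivative $\varepsilon/2$-close to $\Id$. Put $\kappa=r/10$. A move \emph{at a point $z$} acts on $B(z,\delta)$ through the rescaled chart at $z$, and sends the framed point $(p,F)$ to $(Lp+v,L\cdot F)$. A \emph{random move} is uniformly distributed.

\subsection{A Markov chain and the signs of the exponents}

Let $S$ be a maximal $r$-separated set of framed points over $\overline U$. Its elements $s=(x_s,F_s)$ are the \emph{states}. Let $\Omega_s$ be the ball of radius $r$ around $s$, with the normalized product of volume and Haar measure. For $\xi=(y,F)$ near $s$, and with $\tau=\tau(x_s)$, put
$$\Phi_s(\xi)=\big(f^\tau y,\ Df^\tau(x_s)\cdot F\big),\qquad w_i^s(\xi)=w_i(Df^\tau(x_s),F).$$
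Let $n_s(\xi)$ be a state nearest to $\Phi_s(\xi)$. This defines a Markov chain on $S$. Call $\xi$ \emph{$\theta$-regular} if
$$|Df^t(x_s)F_1|\ge\theta t^{-2}\|Df^t(x_s)\|\quad(1\le t\le N),\qquad |Df^\tau(x_s)F_1|\ge\theta\|Df^\tau(x_s)\|.$$
The vector $F_1$ has bounded density on the sphere. So for any linear map $L$, the probability that $|LF_1|<b\|L\|$ is at most $Cb$. Fix $\theta$ so that at least half of $\Omega_s$ is $\theta$-regular.

The next lemma says that, by discarding half of the transitions, one can force an additive functional to be almost non-negative along all paths, or almost non-positive along all paths. It is proved in Appendix~\ref{App:median}.

\begin{Lemma}\label{median}
Let $S$ be a finite non-empty set. For each $s\in S$, let $E_s$ be a probability space, with measurable maps $n_s:E_s\to S$ and $w_s:E_s\to\RR$, the latter bounded. Given $\kappa>0$, there are a non-empty set $S'\subset S$, a sign $\sigma$, a function $\Psi:S'\to\RR$, and sets $E'_s\subset E_s$ of probability at least $1/2$ for $s\in S'$, such that on $E'_s$
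$$n_s\in S'\qquad\text{and}\qquad \sigma w_s+\Psi\circ n_s-\Psi(s)\ge-\kappa .$$
\end{Lemma}

Apply the lemma successively to $w_1^s,\dots,w_d^s$, starting from the $\theta$-regular part of $\Omega_s$. We get a non-empty set $S_*\subset S$, signs $\sigma_i$, functions $\Psi_i$ on $S_*$, and sets $E_s\subset\Omega_s$ of $\theta$-regular points, of probability at least $2^{-d-1}$, such that for $s\in S_*$ and $\xi\in E_s$
$$n_s(\xi)\in S_*,\qquad \sigma_iw_i^s(\xi)+\Psi_i(n_s\xi)-\Psi_i(s)\ge-\kappa\quad(1\le i\le d).$$

Let $E_s^+$ be the $\varrho$-neighborhood of $E_s$, where $\varrho=e^{-C_0N}$. The maps $\Phi_s$ and $w_i^s$ have Lipschitz constants $e^{O(N)}$. So if $C_0$ is large, every $\xi\in E_s^+$ is $\theta/2$-regular, and $\Phi_s(\xi)$ is within $2r$ of a state $s'\in S_*$ with
\begin{equation}\label{signs}
\sigma_iw_i^s(\xi)+\Psi_i(s')-\Psi_i(s)\ge-2\kappa\quad(1\le i\le d).
\end{equation}

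Let $s\in S_*$. A framed point $(y,F)$ is \emph{$s$-good} if $(y+u\delta F_1,F)\in E_s$ for a set of $u\in[-r/2,r/2]$ of measure at least $qr$. It is \emph{almost $s$-good} if the same holds with $E_s^+$. Any point within $\varrho/2$ of an $s$-good point is almost $s$-good.

\begin{Lemma}\label{move}
There is $q>0$, depending only on $r$ and $d$, with the following property. Let $\xi=(y,F)$ be within $2r$ of $s\in S_*$, and let $d(y,z)\le r\delta$. With probability at least $q$, a random move $(v,L)$ at $z$ sends $\xi$ to an $s$-good point and satisfies $\sigma_iw_i(L,F)\ge5\kappa$ for all $i$.
\end{Lemma}

\begin{proof}
Write $L=F^+TF^{-1}$, where $F^+=L\cdot F$. All pairs with $\|F^+-F_s\|\le r$ and $\|T-\Id\|\le r$ occur, and on this set the law of $(F^+,T)$ has density bounded below. The conditions $\sigma_i\log T_{ii}\ge5\kappa$ define a set of matrices $T$ of positive measure in this range.

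Let $p$ be the position of $y$ in the rescaled chart. For fixed $L$ and $|u|\le r/2$, the point $Lp+v+uF_1^+$ is uniformly distributed in a ball of radius $10r$ which contains the $r$-ball around $x_s$. So for each $u$, with probability at least some $c_1=c_1(r,d)$, the sign conditions hold and $(Lp+v+uF_1^+,F^+)\in E_s$. By Fubini's theorem we may take $q=c_1/2$.
\end{proof}

\subsection{A sparse random perturbation}

Put $K=N^2$. Partition $M$ into the Voronoi cells of a maximal $K\delta$-separated set. A cell has diameter at most $2K\delta$, and a ball of radius $RK\delta$ meets at most $C(1+R)^d$ cells. For each cell $Z$ choose, independently, a uniformly distributed \emph{center} $z_Z\in Z$ and a random move at $z_Z$. Denote these data by $\omega_Z$. The center $z_Z$ is \emph{isolated} if
$$f^t(B(z_Z,2\delta))\cap B(z_{Z'},2\delta)=\emptyset\quad\text{for all }|t|\le t_1\text{ and all }Z'\text{ with }(t,Z')\ne(0,Z).$$

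Let $\xi=(y,F)$ be almost $s$-good. Put $\tau=\tau(x_s)$ and $a_t=|Df^t(x_s)F_1|$. By regularity and \eqref{tau},
\begin{equation}\label{at}
a_t\ge ce^{\lambda t},\qquad a_t\le\frac2\theta\, e^{-\lambda(\tau-t)}a_\tau\qquad(0\le t\le\tau).
\end{equation}
In particular $a_\tau\ge e^{cN}$. Choose $(3r/a_\tau)$-separated parameters $u_1,\dots,u_m\in[-r/2,r/2]$, with $m\ge qa_\tau/6$, such that the points $y_j=y+u_j\delta F_1$ satisfy $(y_j,F)\in E_s^+$. Let $\xi_j=\Phi_s(y_j,F)$, and let $s_j$ be the state given by \eqref{signs}. The balls $B_j=B(f^\tau y_j,r\delta)$ are disjoint.

Put $b=3+1/\theta$. A cell $Z$ is \emph{successful} for $(s,\xi)$ if, for some $j$:
\begin{itemize}
\item[(S1)] $z_Z$ is isolated and lies in $B_j$;
\item[(S2)] $f^ty_j$ is at distance more than $b\delta$ from every center, for $t_1<t<\tau-t_1$;
\item[(S3)] the move of $Z$ satisfies the conclusion of Lemma~\ref{move} for $\xi_j$ and $s_j$.
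\end{itemize}

\begin{Lemma}\label{success}
If $t_1$ is large, then $N$ is large, and then $\delta$ is small, the probability that fewer than $c\,a_\tau K^{-d}$ cells are successful for $(s,\xi)$ is at most $\exp(-e^{cN})$.
\end{Lemma}

\begin{proof}
Let $J=\{y+u\delta F_1:|u|\le r/2\}$. The curve $f^t(J)$ is almost straight and has length about $ra_t\delta$. Hence it comes within $b\delta$ of at most $C(1+a_t/K)$ cells. Let $\cO$ be the set of these cells, over all $t_1<t<\tau-t_1$. By \eqref{at},
$$\#\cO\le C(N+e^{-\lambda t_1}a_\tau/K).$$

Say that $Z$ \emph{conflicts} with $Z'$ if, for some $|t|\le t_1$ with $(t,Z')\neq(0,Z)$, the map $f^t$ sends a point of the $2\delta$-neighborhood of $Z$ into that of $Z'$. A cell near $f^\tau(J)$ conflicts with at most $C'$ cells. There are finitely many periodic points of period at most $t_1$, and they are hyperbolic. So a cell near $f^\tau(J)$ that conflicts with itself lies within $C'K\delta$ of one of them, and there are at most $C'$ such cells. This bound does not depend on the conformal factor, since $\delta$ is chosen last.

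A \emph{target} is a cell that meets some $B_j$, is not in $\cO$, and does not conflict with itself. Given a configuration $\omega$, let $\pi_Z(\omega)$ be the probability that $Z$ is successful when $\omega_Z$ alone is chosen again.

\begin{Claim}
For every $\omega$, the sum of $\pi_Z(\omega)$ over the targets is at least $c\,a_\tau K^{-d}$.
\end{Claim}

To prove the claim, we discard three kinds of indices $j$.
\begin{itemize}
\item Those for which $B_j$ meets a cell that is not a target. A cell meets at most $CK$ of the balls $B_j$. So there are at most $Ce^{-\lambda t_1}a_\tau+C'NK$ such indices.
\item Those for which (S2) fails. At time $t$ at most $C(1+a_t/K)$ centers are involved, and each affects at most $Ca_\tau/a_t$ indices. Summing over $t>t_1$ gives at most $Ca_\tau(e^{-\lambda t_1}+N/K)$ indices.
\item Those for which $f^t(B(f^\tau y_j,3\delta))$ meets some $B(z_Z,2\delta)$, with $|t|\le t_1$. There are at most $C'(1+a_\tau/K)$ of them.
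\end{itemize}
If $t_1$ is large and then $N$ is large, at least $m/2$ indices remain. Let $j$ be one of them and let $Z$ meet $B_j$. If the new center of $Z$ falls in $B_j$, it is isolated. Moreover (S2) still holds, because $Z\notin\cO$. By Lemma~\ref{move}, the pair $(j,Z)$ contributes at least $q\Leb(Z\cap B_j)/\Leb(Z)$. Summing over $Z$ and $j$ proves the claim.

\smallskip
Split the targets into $C'$ classes, with no two conflicting cells in the same class. The success of a target $Z$ depends only on $\omega_Z$, on the cells that conflict with $Z$, and on the cells of $\cO$. So, conditionally on all data outside one class, the successes in that class are independent and have probabilities $\pi_Z(\omega)$.

There are at most $Ca_\tau$ targets. By Hoeffding's inequality, the probability that the number of successes in a class is less than its conditional mean minus $a_\tau K^{-d}/N$ is at most $\exp(-c\,a_\tau K^{-2d}N^{-2})$. A union bound over the classes and the claim give the lemma.
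\end{proof}

Let $\varrho'=\varrho^2$. For each $s\in S_*$ choose a $\varrho'$-dense subset of the almost $s$-good points, with $e^{O(N)}$ elements. Call its elements \emph{test points}.

The event in Lemma~\ref{success} depends only on the cells within $e^{O(N)}\delta$ of the points $f^t(x_s)$, $0\le t\le 2N$. Each cell is concerned in this way by $e^{O(N)}$ test points. So each of these events shares data with at most $e^{O(N)}$ others, uniformly in $\delta$. We apply the Lov\'asz local lemma \cite{AlS16}: if finitely many events have probability at most $p$, each is independent of the family of all others except at most $D$ of them, and $ep(D+1)\le1$, then with positive probability none occurs. It gives a configuration in which \emph{every test point has at least $c\,a_\tau K^{-d}$ successful cells}. We fix such a configuration.

\subsection{The proof of Theorem~\ref{almost}}

A ball $B=B(z_B,\delta)\subset U$ with an isolated center is called \emph{active}. Let $h_1$ act on each active ball $B$ by its move $(v_B,L_B)$, and be the identity elsewhere.

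An \emph{edge} is a triple $e=(B,t,B')$, where $B,B'$ are active and $\lambda N/\log A\le t\le N$. Let $P_e$ be the set of $y\in\overline B(z_B,\delta/2)$ such that $f^ty\in\overline{B'}$ and the points $f^jy$, $0<j<t$, are at distance at least $2\delta$ from all centers. These compact sets are at distance at least $e^{-O(N)}\delta$ from each other.

Near $P_e$, in the charts of $B$ and $B'$, the map $f^t$ differs from an affine map by $O(\delta^2)$, and its derivative differs by $O(\delta)$, with constants depending on $N$. Using bump functions we get a diffeomorphism $h_2$, supported in the active balls, such that $f^t\circ h_2$ is affine on each $P_e$. It moves points by $O(\delta^2)$ and its derivative is $o(1)$-close to $\Id$. Put
$$g=f\circ h_2\circ h_1 .$$
This is a $C^\infty$ perturbation of size $\varepsilon$. On the compact set $X_e=\overline B(z_B,\delta/2)\cap h_1^{-1}(P_e)$, the first return $R$ of $g$ to the union of the closed active balls is $g^t$. It is affine in the charts. Let $L_e$ be its linear part.

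A triple $(\xi,B,s)$, with $\xi=(x,F)$, is \emph{admissible} if $B$ is active, $d(x,z_B)\le2r\delta$, the move of $B$ sends $\xi$ to an almost $s$-good point, and $\sigma_iw_i(L_B,F)\ge4\kappa$ for all $i$. Its \emph{segment} is $I(\xi)=\{x+u\delta F_1:|u|\le r\}$, drawn in the chart of $B$.

\begin{Lemma}\label{closed}
The segment of an admissible triple $(\xi,B,s)$ contains disjoint subsegments that fill a proportion at least $cK^{-d}$ of it and have the following property. Each lies in some $X_e$ and is mapped by $R$ onto the segment of an admissible triple $(\xi',B',s')$, whose frame is $L_e\cdot F$, and
\begin{equation}\label{drift}
\sigma_iw_i(L_e,F)+\Psi_i(s')-\Psi_i(s)\ge\kappa\qquad(1\le i\le d).
\end{equation}
\end{Lemma}

\begin{proof}
Let $\xi^+$ be the image of $\xi$ by the move of $B$, and take a test point for $s$ within $\varrho'$ of $\xi^+$. Consider a successful cell for this test point, with index $j$ and ball $B'$. In $h_1(I(\xi))$ take the subsegment centered at the point of parameter $u_j$, with half-length $2r\delta/a_\tau$.

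This subsegment lies in $P_e$, where $e=(B,\tau,B')$. Indeed, its iterates stay $2\delta$ away from all centers for $0<t\le t_1$ because $z_B$ is isolated, and for $\tau-t_1\le t<\tau$ because $z_{B'}$ is isolated. At the other times we use (S2), since by \eqref{at} the iterates have half-length less than $\delta/\theta$.

The midpoint and the frame $L_e\cdot F$ of its image by $f^\tau\circ h_2$ form a framed point $\xi'$ at distance $e^{O(N)}\varrho'+o(1)$ from $\xi_j$. This is much smaller than $\varrho$ if $C_0$ is large. So $(\xi',B',s_j)$ is admissible by (S3). The image contains $I(\xi')$, and we keep only the part that maps onto $I(\xi')$.

The segments kept are disjoint. Each has relative length at least $c/a_\tau$, and there are at least $c\,a_\tau K^{-d}$ of them. Finally, \eqref{drift} follows from \eqref{signs} and $\sigma_iw_i(L_B,F)\ge4\kappa$, with an error less than $\kappa$.
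\end{proof}

Lift $R$ to framed points by $\widehat R(x,F)=(Rx,L_e\cdot F)$ for $x\in X_e$, and put $w_i(x,F)=w_i(L_e,F)$. Let $\cY$ be the set of framed points at which all iterates of $\widehat R$ are defined and
\begin{equation}\label{Y}
\sigma_i\sum_{j=n}^{n'-1}w_i\circ\widehat R^j\ge\kappa(n'-n)-2\max|\Psi_i|\qquad\text{for all }n<n'\text{ and all }i.
\end{equation}
This set is compact and forward invariant. The map $\widehat R$ and the function $\phi=\sum_{\sigma_i=+1}w_i$ are continuous on it. By Lemma~\ref{closed} and nested intersections, every admissible segment, with its frame, meets $\cY$.

Good points exist by Lemma~\ref{move}, so test points exist, and any successful cell gives an admissible triple. The triple stays admissible if we move its base point slightly and keep its frame $F_0$. Let $\mathcal I_n$ be the set of itineraries $(e_0,\dots,e_{n-1})$ of the points of $\cY$ with frame $F_0$. By Lemma~\ref{closed} and Fubini's theorem, the points that follow one of these itineraries have volume at least $c_*(cK^{-d})^n$, where $c_*>0$ does not depend on $n$.

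On the other hand, $R^n$ is affine on the set of points with a given itinerary, and maps it from one ball into another. So this set has volume at most a constant times the inverse of the product of those singular values of $L_{e_{n-1}}\cdots L_{e_0}$ that exceed $1$. In the frames this matrix is triangular, and one of its principal minors is $e^{S_n\phi}$, where $S_n\phi$ is the Birkhoff sum. Hence the volume is at most a constant times $e^{-S_n\phi}$. Therefore
$$\liminf_{n\to\infty}\frac1n\log\sum_{\mathcal I_n}e^{-S_n\phi}\ge-C\log N .$$

Let $\mathcal P$ be the partition of $\cY$ into the open and closed sets lying over the $X_e$. Misiurewicz's proof of the variational principle \cite[Theorem 9.10]{Wal82}, applied to one point for each itinerary, gives an invariant measure $\widehat\mu$ on $\cY$ with
$$h_{\widehat\mu}(\widehat R,\mathcal P)\ge\int\phi\,d\widehat\mu-C\log N .$$
Passing to an ergodic component, we may assume that $\widehat\mu$ is ergodic.

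The projection of $\widehat\mu$ to $M$ is ergodic for $R$, and its entropy is at least $h_{\widehat\mu}(\widehat R,\mathcal P)$. Since the cocycle is triangular in the frames, its Lyapunov exponents are the numbers $\int w_i\,d\widehat\mu$. By \eqref{Y} they are non-zero and have the signs $\sigma_i$. So the positive ones add up to $\int\phi\,d\widehat\mu$.

Let $\mu$ be the corresponding ergodic measure of $g$. It is hyperbolic and supported in $U$. The return times are at least $cN$, so Abramov's formula gives $\df(\mu)\le C(\log N)/N$. Since $N$ is arbitrarily large and $\varepsilon$ is arbitrary, Theorem~\ref{almost} follows. \qed

\section{Affine towers}\label{S:towers}

In this section all diffeomorphisms satisfy $\|Dg^{\pm1}\|<A$, where $A\ge e$, and $C,c$ depend only on $A$ and $d$. We use the following form of Katok's theorem.

\begin{Theorem}[Avila-Crovisier-Wilkinson {\cite[Theorem B$'$]{ACW21}}]\label{ACW}
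Let $\mu$ be an ergodic hyperbolic measure with positive entropy of a $C^2$ diffeomorphism $f$, and let $\eta>0$. There are a $C^2$ diffeomorphism $g$, arbitrarily $C^1$-close to $f$, and a horseshoe $\Lambda$ of $g$, arbitrarily close to $\supp\mu$, such that $h_{\rm top}(g|_\Lambda)>h_\mu(f)-\eta$. Moreover, in a chart defined near $\Lambda$, the map $g$ is locally affine with a constant diagonal linear part. The diagonal entries are positive and distinct, and their logarithms are $\eta$-close to the exponents of $\mu$.
\end{Theorem}

We have no control on the distortion of this chart. In particular, the coordinate directions may make very small Riemannian angles. Our perturbations must be small independently of this distortion.

\subsection{The covering property}

\begin{Definition}
An \emph{affine tower of height $n$} for $g$ consists of a chart, a cube $Q=Q^u\times Q^s$ in this chart, rescaled to be $[-1,1]^k\times[-1,1]^{d-k}$, and finitely many boxes $R_i=R_i^u\times Q^s$, such that:
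\begin{itemize}
\item The \emph{floors} $g^t(R_i)$, $0\le t<n$, are pairwise disjoint and lie in the chart. On each floor $g$ is affine, and its linear part is a positive multiple of a fixed positive diagonal matrix.
\item The maps $T_i=g^n|_{R_i}$ have the same linear part $\operatorname{diag}(e^{n\chi_1},\dots,e^{n\chi_d})$, where $\chi_1>\dots>\chi_k>0>\chi_{k+1}>\dots>\chi_d$.
\item $R_i^u\subset\frac14Q^u$, and $T_i(R_i)=Q^u\times R_i^s$ with $R_i^s\subset\frac14Q^s$.
\end{itemize}
Write $Q^u=[-1,1]\times Y$, with coordinates $(x,y)$. The action of $T_i$ on $Q^u$ is $(x,y)\mapsto(ax+a_i,By+b_i)$, and we write $T_iy=By+b_i$. The tower is \emph{$K$-covering} if there are a non-empty compact set $E$ and an open set $G$, with $E\subset G\subset Y$, such that
$$\#\{i:T_iy\in E\}\ge a/K\qquad\text{for every }y\in G .$$
\end{Definition}

If $k=1$, then $Y$ is a point and we put $\|B\|=\det B=1$. Since the boxes $R_i^u$ are disjoint,
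\begin{equation}\label{mult}
\#\{i:T_iy\in Y\}\le a/4\quad\text{for all }y,\qquad\text{and this set is empty if }y\notin\tfrac14Y .
\end{equation}

\begin{Proposition}\label{cover}
Given $\lambda,\varepsilon,\eta'>0$, there is $\eta>0$ with the following property. Let $\mu$ be an ergodic hyperbolic measure of a $C^2$ diffeomorphism, with $\lambda_1(\mu)\ge\lambda$ and $\df(\mu)<\eta$. Then for arbitrarily large $n$ there is a $C^2$ perturbation of size $\varepsilon$ with an $e^{\eta'n}$-covering affine tower of height $n$. The exponents $\chi_l$ are $\eta'$-close to those of $\mu$. The tower lies in any prescribed neighborhood of $\supp\mu$, the chart does not depend on $n$, and the diameters of the floors tend to $0$ as $n\to\infty$.
\end{Proposition}

\begin{proof}
Let $\varepsilon'=c\varepsilon<1$, with $c$ small, and put $L(\gamma)=\lceil4\log A/\gamma\rceil+1$. Choose $\gamma_0=\min(\eta',\lambda)/10$, and then $\gamma_1,\dots,\gamma_{d+1}$ such that $\gamma_{j+1}\le\gamma_j/10$ and
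\begin{equation}\label{thresholds}
\frac{C_1\gamma_{j+1}}{\varepsilon'}\le\min\Big\{\frac12,\ \frac{\eta'}4,\ \frac{\lambda}{10(L(\gamma_j)+1)}\Big\}.
\end{equation}
Here $C_1=C_1(A,d)$ is a large constant. Put $\eta=\gamma_{d+1}$.

Apply Theorem~\ref{ACW}, and let $\mathbf A=\operatorname{diag}(e^{\chi_l^0})$ be the linear part. One of the $d+1$ intervals $(\gamma_{j+1},\gamma_j)$ contains no $\chi_l^0$. Call it $(\gamma',\gamma)$. The entropy $h$ of $\Lambda$ is at least $\sum(\chi_l^0)^+-(d+2)\eta$.

\smallskip
\emph{Step 1: a tower with no weak expansion.}
The horseshoe is conjugate to an irreducible subshift of finite type. Recode it so that some vertex has no short loop. The numbers $N_m$ of first-return loops of length $m$ at this vertex satisfy $\sum N_me^{-mh}=1$. Hence $N_{n_0}\ge e^{n_0(h-\eta)}+1$ for some $n_0$. These loops, taken as letters, define a full shift for $g^{n_0}$. Label each point of the resulting subhorseshoe by its current letter and its position in that letter. Points with different labels are uniformly separated. Fix a letter $*$.

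Let $n$ and $\ell$ be large multiples of $n_0$ such that $\varsigma=\varepsilon'\ell/n\in[2\gamma',3\gamma']$. Consider the words $\omega$ of $n/n_0$ letters that begin with $\ell/n_0$ letters $*$ and contain no other $*$. Let $p_\omega$ be the corresponding points of period $n$. By the pigeonhole principle, at least $e^{n(h-\eta)-C\ell}$ of them lie within $A^{-6\ell}$ of one of them, $p$. Keep only these words, and take $p$ as the origin.

For $0\le t<\ell$, precompose $g$ with a diffeomorphism that is supported in the ball of radius $A^{-2\ell}$ around $g^t(p)$, and equals the homothety of ratio $e^{-\varepsilon'}$ centered at $g^t(p)$ on a ball of comparable radius. A homothety looks the same in every norm. So with cut-off functions that are radial for the Riemannian norm, this perturbation has size $C\varepsilon'$.

Two points of the subhorseshoe at distance $O(A^{-2\ell})$ have the same labels for the next $\ell+n_0$ iterates. By the form of the words, the orbit of $p_\omega$ therefore comes this close to $g^t(p)$ only at time $t$ modulo $n$. In particular the supports are disjoint.

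Let $Q$ be the cube of radius $A^{-4\ell}$ around $p$. Call the $l$-th coordinate unstable if $\chi_l^0\ge\gamma$, and stable otherwise. Put
$$T_\omega(z)=p_\omega+\mathbf A^n(e^{-\varsigma n}z-p_\omega),\qquad R_\omega=T_\omega^{-1}(Q^u\times\RR^{d-k})\cap(\RR^k\times Q^s).$$
The exponents $\chi_l=\chi_l^0-\varsigma$ are at least $\gamma/2$ or at most $-\gamma'$. Also $e^{\varsigma n}$ and $e^{\gamma'n}$ are at most $A^\ell$. It follows that, for $n$ large, $R^u_\omega\subset\frac1{10}Q^u$ and the stable part of $T_\omega(R_\omega)$ lies in $\frac1{10}Q^s$. It also follows, coordinate by coordinate, that the perturbed orbit of a point of $R_\omega$ stays within $O(A^{-3\ell})$ of the orbit of $p_\omega$ for $n$ steps. So this orbit undergoes exactly the $\ell$ homotheties, and the return map is $T_\omega$.

If two floors met, then two words would coincide, or a proper suffix of one word would be a prefix of another. The latter is impossible. So we have an affine tower. The same estimates hold with $2Q$ in place of $Q$.

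Let $\cA$ be its set of branches. By \eqref{thresholds},
$$\#\cA\ge\frac{a\det B}{K_1},\qquad K_1=e^{\eta_1n},\qquad\eta_1=\frac{C_1\gamma'}{\varepsilon'},\qquad a\ge e^{\lambda n/2}.$$
If $k=1$, the proof is complete.

\smallskip
\emph{Step 2: random translations.}
Put $r=A^{-2n}$ and $L=L(\gamma)$. The boxes for $2Q$ leave a margin of at least $A^{-n}$ around each $R_i$. So we may replace each $b_i$ by $b_i+v_i$, for any $v_i\in[-r,r]^{k-1}$, by a perturbation whose size tends to $0$ as $n\to\infty$.

Split $\cA$ into two halves $\cA_1,\cA_2$. Choose $v_i$ uniformly and independently for $i\in\cA_1$, and put $v_i=0$ on $\cA_2$. The words $i\omega$, with $i\in\cA_1$ and $\omega\in\cA_2^L$, define an affine tower of height $(L+1)n$. Its floors are disjoint because a letter of $\cA_1$ occurs only in the first position. We show that it is covering for some choice of the $v_i$. Below, $T_i$ denotes the map before translation.

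The boxes $Y_\omega=T_\omega^{-1}(Y)$, for $\omega\in\cA_2^L$, have sides less than $r/2$. Each point lies in at most $a^L$ of them. Put
$$\psi(p)=(2r)^{1-k}\sum\big\{\Leb(Y_\omega):\ Y_\omega\subset p+[-r/2,r/2]^{k-1}\big\},\qquad F(y)=\sum_{i\in\cA_1}\psi(T_iy).$$
Then $\psi\le a^L$, the function $\psi$ is supported in $Y$, and its mean on $Y$ is at least $c(a/3K_1)^L$. Hence $F\le a^{L+1}$, the function $F$ is supported in $\frac14Y$, and its mean on $Y$ is at least $\beta a^{L+1}$, where $\beta=c(3K_1)^{-L-1}$. So the set $E_0=\{F\ge\beta a^{L+1}/2\}$ has relative measure at least $\beta/2$ in $Y$.

Let $G$ be the open $r'$-neighborhood of $E_0$, where $r'=rA^{-n}/2$. For $y\in G$, put
$$X_i(y)=\#\{\omega\in\cA_2^L:\ T_\omega(T_iy+v_i)\in E_0\}\in[0,a^L].$$
Take $y'\in E_0$ within $r'$ of $y$. The cube $T_iy+[-r,r]^{k-1}$ contains $T_iy'+[-r/2,r/2]^{k-1}$. So the expectation of $X_i(y)$ is at least $\psi(T_iy')\beta/2$, and that of $\sum_iX_i(y)$ is at least $\beta^2a^{L+1}/4$. The $X_i(y)$ are independent, and Chernoff's inequality gives
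$$\mathbb P\Big(\sum_iX_i(y)<\beta^2a^{L+1}/8\Big)\le\exp(-\beta^2a/32).$$
By \eqref{thresholds}, $\beta^2a\ge e^{\lambda n/4}$ for $n$ large.

Take a net of $G$ of mesh $r'A^{-(L+1)n}/2$, with $e^{O(n)}$ points. For some choice of the $v_i$, we have $\sum_iX_i\ge\beta^2a^{L+1}/8$ at every point of the net. Let $E$ be the closed $r'/2$-neighborhood of $E_0$. Then every $y\in G$ is sent into $E$ by at least $\beta^2a^{L+1}/8$ words. Finally, $8/\beta^2\le e^{\eta'(L+1)n}$ for $n$ large, because $2\eta_1<\eta'$.
\end{proof}

\subsection{Spreading a perturbation along a tower}

From now on we use the towers of Proposition~\ref{cover}, with $n$ large. Thus the Riemannian norm varies by a factor at most $2$ on each floor.

\begin{Lemma}\label{spread}
Let $1\le j\le k$ and $e\le K\le e^n$. There are $\vartheta>0$ and vectors $m_i$, with $j$-th coordinate $1$, such that the following holds. Let $\xi_i$ be $C^1$ functions with compact support in the interior of $R_i$, satisfying
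$$K^{-1}\le1+\partial_j\xi_i\le K,\qquad|\xi_i|\le\vartheta,\qquad|\partial_l\xi_i|\le\vartheta\quad(l\ne j).$$
Then there is a perturbation of size $C(\log K)/n$, supported in the floors, whose return map on $R_i$ is $p\mapsto T_i(p+\xi_i(p)m_i)$. It is $C^2$ if the $\xi_i$ are.

If $j=1$, one can take $m_i=e_1$, at the cost of adding $C_2Ke^{-(\chi_1-\chi_2)n/3}$ to the size. Here $C_2$ does not depend on $n$.
\end{Lemma}

\begin{proof}
Fix $i$ and omit it. Identify the floor $g^t(R)$ with $R$ by the affine map $g^t$. Let $|\cdot|_t$ be the Riemannian norm at a point of this floor, and let $\ell$ be the $j$-th coordinate form. Choose $n_t$ with $\ell(n_t)=1$ and $|n_t|_t\,|\ell|_t=1$.

Let $n'=\lfloor n/2\rfloor$ and $\pi(s)=\min(s,1-s)+1/K$. Choose $0=s_0<\dots<s_{n'}=1$ so that the intervals $[s_t,s_{t+1}]$ have equal mass for $ds/\pi(s)$. The total mass is at most $2\log K$ and $\pi$ is $1$-Lipschitz, so
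$$(s_{t+1}-s_t)/\pi(s_t)\le C(\log K)/n .$$
For $t\le n'$ put
$$m^t=\sum_{t'<t}(s_{t'+1}-s_{t'})n_{t'},\qquad\Theta_t(p)=p+\xi(p)m^t .$$
We have $\ell(m^t)=s_t$, so $1+d\xi(m^t)=1+s_t\partial_j\xi+O(\vartheta)>0$. Hence $\Theta_t$ is a diffeomorphism of $R$ with compact support in its interior.

For $t<n'$, precompose $g$ on the $t$-th floor with $\Theta_{t+1}\circ\Theta_t^{-1}$. The return map becomes $T\circ\Theta_{n'}$, and we put $m=m^{n'}$. We have
$$D(\Theta_{t+1}\circ\Theta_t^{-1})-\Id=(s_{t+1}-s_t)\,\frac{n_t\otimes d\xi}{1+d\xi(m^t)}.$$
Since $|\partial_j\xi|/(1+s\,\partial_j\xi)\le1/\pi(s)$, the $|\cdot|_t$-norm of this operator is at most $C(\log K)/n+O(\vartheta)$. This proves the first assertion.

Let $j=1$. On the last floor, precompose $g$ with the map that sends $p+\xi(p)m$ to $p+\xi(p)e_1$. Its size is at most $CK|e_1-m|_{n-1}|\ell|_{n-1}+O(\vartheta)$. The vector $e_1-m$ is a convex combination of the vectors $e_1-n_t$, with $t<n'$, which lie in $\ker\ell$. The product $|e_1-n_t|_t|\ell|_t$ is bounded in terms of the distortion of the chart. In the Euclidean norm of the chart, this product is multiplied by at most $e^{-(\chi_1-\chi_2)}$ at each further iterate. This gives the stated bound.
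\end{proof}

\subsection{Separating the top exponent}

The construction in Section~\ref{S:fat} needs a gap $\chi_1-\chi_2$ much larger than $(\log K)/n$. The next lemma lowers $\chi_2$ and keeps the defect small.

\begin{Lemma}\label{lower}
Suppose that the tower is $K$-covering and that $0<\gamma<\min(1,\chi_2)/2$. If $n$ is large, there is a $C^2$ perturbation of size $C\gamma$ with an ergodic measure in the floors whose exponents are $\chi_1,\chi_2-\gamma,\chi_3,\dots,\chi_d$ and whose defect is at most $\log(4K)/n$.
\end{Lemma}

\begin{proof}
Put $\theta=e^{-\gamma n}$ and $B_l=e^{n\chi_l}$, and denote the second coordinate by $t$. Let $\varrho>0$ be very small. The \emph{cores} are the intervals $[m\varrho,(m+\frac12)\varrho]\subset[-1,1]$, with $m$ an integer. Take a smooth $\varrho$-periodic function $\zeta$ such that $|\zeta|\le\varrho$, $\theta\le1+\zeta'\le3$, and $1+\zeta'=\theta$ on the cores.

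Let $R_i'\subset R_i$ be the branch corresponding to the cube $\frac12Q$. Let $\xi_i$ be $\zeta(t)$ times a bump function that is supported in the interior of $R_i$ and equals $1$ on $R_i'$. For $\varrho$ small, Lemma~\ref{spread} applies with $j=2$ and with $2/\theta$ in place of $K$.

Over each core, the new return map on $R_i'$ is affine. It multiplies the coordinate $t$ by $\theta B_2$, and on the hyperplane $\{t=0\}$ it has the same linear part as $T_i$. It differs from $T_i$ by $O(\varrho)$, and the difference depends only on $t$.

Form a graph whose vertices are the cores. There is an edge $(I,i,I')$ when $I$ lies in the $t$-projection of $R_i'$ and its new image under the $i$-th branch contains $I'$. Each bi-infinite path is followed by exactly one orbit: solve first for $t$, then for the other unstable coordinates backwards and the stable coordinates forwards. So the edge shift embeds in the return map. All its ergodic measures have the stated exponents.

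It remains to bound the spectral radius of the graph. Let $\bar e(t)$ and $\bar g(t)$ be the measures of the slices of $E$ and $G$ at $t$. Integrating the covering property over a slice gives
$$\sum_i\bar e(T_it)\ge\frac aK\,B_3\cdots B_k\,\bar g(t).$$
Put $u(I)=\inf_I\bar g$. This vector is non-zero for $\varrho$ small.

Let $t\in I$ and $\bar e(T_it)>0$. Since $E\subset\frac14Y$, there are at least $\theta B_2/4$ edges $(I,i,I')$. Each such $I'$ is within $O(\varrho)$ of $T_it$. As $G$ is a neighborhood of $E$, we get $u(I')\ge\bar e(T_it)$. Therefore
$$\sum_{(I,i,I')}u(I')\ge\frac{\theta a\det B}{4K}\,u(I)\qquad\text{for every }I.$$
So the spectral radius is at least $\theta a\det B/4K$. An ergodic measure of maximal entropy of the edge shift gives the required measure.
\end{proof}

\section{Horseshoes with a physical measure}\label{S:fat}

\subsection{Shrinking the gaps}

In this subsection we consider only the unstable coordinates. Let $T:\bigcup R_i^u\to Q^u$ be the expanding map with branches $T_i$. For a word $\omega$, let $[\omega]\subset Q^u$ be its cylinder.

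\begin{Proposition}\label{fat}
Suppose that the tower is $K$-covering, with $K\ge2$ and $a>8K\|B\|$. Then there is a $C^1$ diffeomorphism $\varphi$ of $Q^u$, equal to the identity near the boundary and changing only the coordinate $x$, such that $(8K)^{-1}\le\partial_x\varphi\le2$ and the following holds.

Let $\Gamma$ be the set on which all iterates of $F=T\circ\varphi$ are defined. Then $F|_\Gamma$ is uniformly expanding and conjugate to the one-sided full shift, and $\Leb(\Gamma)>0$. Moreover, $\Leb|_\Gamma$ is equivalent to the Gibbs state $\nu$ of a H\"older potential on the shift, and $h_\nu(F)=\int\log|\det DF|\,d\nu$.
\end{Proposition}

\begin{proof}
We redistribute length on each horizontal line, so that a positive part of it is carried by the Cantor set.

\smallskip
\emph{Step 1: the weights.}
For a function $v$ supported in $Y$, put $Pv(y)=\frac2a\sum_iv(T_iy)$. By \eqref{mult}, $\|P\|\le1/2$ in the uniform norm, and $Pv$ is supported in $\frac14Y$. Take a smooth function $\rho_*:Y\to[0,1]$, equal to $1$ on $E$ and with compact support in $G$. Then $P\rho_*\ge2/K$ on $G$. Put
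$$\rho=\sum_{l\ge0}P^l\rho_*,\qquad w=1-\rho_*/\rho,$$
with $w=1$ outside the support of $\rho_*$. Then $\rho\le2$, $1/K\le w\le1$, and $P\rho=w\rho$.

These functions need not be smooth, so we truncate them. Choose $\alpha>0$ with $2K\|B\|^{1+\alpha}<a$, and put $l(j)=l_0+\lfloor\alpha j\rfloor$. Let
$$\rho_j=\sum_{l\le l(j)}P^l\rho_*,\qquad w_j=1-\rho_*/\rho_j\in[1/K,1].$$
These functions are smooth, with $C^1$ norms $O(\|B\|^{\alpha j})$. They differ from $\rho$ and $w$ by at most $K^22^{-l(j)}$. In particular $w$ is H\"older continuous.

Let $\psi:Y\to[0,1]$ be smooth, equal to $1$ on $\frac12Y$, and with compact support in the interior of $Y$. Put $\tau_j=(j+j_0)^{-2}$ and $s_j=K^2\sum_{l\ge j}\tau_l$, and define
$$h_j=(1+s_j)\rho_j+\tau_j\psi,\qquad q_j=h_j-w_j^{-1}Ph_{j+1}.$$
Up to a common factor, $h_j$ will be the extra length given to a cylinder of level $j$, and $q_j$ the part of it that is not passed on to the next level.

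Let $q=K^2\rho+\psi-w^{-1}P\psi$. On $\frac14Y$ we have $q\ge1/2$. Indeed, on the support of $\rho_*$ we have $K^2\rho\ge2K\ge w^{-1}P\psi$, and elsewhere $w^{-1}P\psi\le1/2$. Using $P\rho=w\rho$, we find on $\frac14Y$
$$q_j=\tau_jq+(\tau_j-\tau_{j+1})w^{-1}P\psi+O(K^42^{-l(j)}).$$
Outside $\frac14Y$ we have exactly $q_j=h_j=\tau_j\psi$. So if $j_0$ is large and then $l_0$ is large, the following hold.
\begin{itemize}
\item[(a)] $\rho\le h_j\le5$ and $0\le q_j\le h_j$. On $\frac14Y$, $q_j\ge\tau_j/4$.
\item[(b)] The ratios $q_j/q_{j+1}$ and $h_j/h_{j+1}$, where defined, lie in $[1/2,2]$ and tend to $1$ uniformly.
\item[(c)] $\sum_j\|\log(w_j/w)\|_\infty<1/10$.
\end{itemize}

\emph{Step 2: the conjugacy.}
Take a smooth function $\beta:[-1,1]\to[0,1]$, with compact support in the interior, such that $\int\beta=1$ and $\beta\ge1/2$ on $[-1/4,1/4]$. For $p=(x,y)$ write $T^lp=(x_l,y_l)$, and put
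$$c_l(p)=\prod_{m<l}\frac2{w_m(y_m)},\qquad W_l=a^{-l}c_l\le(2K/a)^l .$$
On a cylinder of level $l$ these are functions of $y$ alone. Define
$$D_j=1+\frac1{10}\Big(-h_0(y)\beta(x)+\sum_{l<j}c_l\,q_l(y_l)\beta(x_l)+c_j\,h_j(y_j)\beta(x_j)\Big),$$
where a term is zero if the corresponding iterate is not defined. The functions $D_j$ are smooth. They are at least $1/2$, they equal $1$ on a fixed neighborhood of $\partial Q^u$, and $D_0=1$.

The difference $D_{j+1}-D_j$ is supported in the cylinders of level $j$. Its integral over a horizontal segment of such a cylinder is
$$\tfrac1{10}W_j\cdot\big(q_j-h_j+w_j^{-1}Ph_{j+1}\big)(y_j)=0 .$$
Hence $H_j(x,y)=\big(-1+\int_{-1}^xD_j(x',y)\,dx',\ y\big)$ is a diffeomorphism of $Q^u$, equal to the identity near the boundary, and $H_{j+1}=H_j$ outside the cylinders of level $j$.

On such a cylinder, the first coordinate of $H_{j+1}-H_j$ is $W_j$ times a bounded function of $(x_j,y_j)$ whose $y_j$-derivative is $O(\|B\|^{\alpha j})$. Therefore
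$$|H_{j+1}-H_j|+|\partial_y(H_{j+1}-H_j)|=O\Big((j+1)\big(2K\|B\|^{1+\alpha}/a\big)^j\Big).$$
So $H_j$ and $\partial_yH_j$ converge uniformly. Since $D_j\ge1/2$, the limit $H$ is a homeomorphism.

\smallskip
\emph{Step 3: the conjugated map is $C^1$.}
Let $H_j'$ be $T_i^{-1}H_jT_i$ on each $R_i^u$, and the identity elsewhere. Put $\varphi_j=H_j'\circ H_{j+1}^{-1}$. Then $\partial_x\varphi_j\circ H_{j+1}=\Delta_j$, where $\Delta_j=(D_j\circ T)/D_{j+1}$ on $\bigcup R_i^u$, and $\Delta_j=1/D_{j+1}\in[1,2]$ elsewhere.

On $\bigcup R_i^u$, compare the numerator and the denominator term by term. The parts $(1-h_0\beta/10)\circ T$ and $1+(q_0-h_0)\beta/10$ both lie in $[1/2,1]$. The term of index $l$ of the numerator and the term of index $l+1$ of the denominator have ratio $\kappa_l$ times one of the ratios in (b), where
$$\kappa_l(p)=\frac{c_l(Tp)}{c_{l+1}(p)}=\frac{w_0(y_0)}2\prod_{m=1}^l\frac{w_m(y_m)}{w_{m-1}(y_m)}\in\Big[\frac1{4K},1\Big].$$
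Hence $(8K)^{-1}\le\Delta_j\le2$.

We check that $\Delta_j$ converges uniformly. Outside the cylinders of level $N$, it does not depend on $j$ for $j>N$. Inside them, the term of index $N-1$ of $D_{j+1}$ is at least $c_{N-1}\tau_{N-1}/80$, by (a). Since $c_{l+1}\ge2c_l$, the terms of index at most $N/2$ form a proportion $O(N^22^{-N/2})$ of the denominator, and likewise of the numerator. For the other terms, the ratios are uniformly close to $\kappa_{N-1}$ when $N$ is large, by (b) and (c). So $(\Delta_j)$ is uniformly Cauchy. On the set $\Lambda^u$ where all iterates of $T$ are defined, its limit is $\kappa_\infty=\lim\kappa_l$.

The $y$-derivative of the first coordinate of $\varphi_j$, taken at $H_{j+1}(p)$, is $\partial_yH_j'-\Delta_j\,\partial_yH_{j+1}$, where we use the first coordinates of $H_j'$ and $H_{j+1}$. It also converges uniformly. So $\varphi_j$ converges in the $C^1$ topology to a diffeomorphism $\varphi$ with the stated bounds.

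By construction, $F=T\circ\varphi=HTH^{-1}$ on $H(\bigcup R_i^u)$. Thus $\Gamma=H(\Lambda^u)$. The matrix $DF$ is triangular, with diagonal entries $a\,\partial_x\varphi>1$ and those of $B$. So $F|_\Gamma$ is uniformly expanding.

\smallskip
\emph{Step 4: the volume.}
Let $\omega$ be a word of length $j$, and fix a horizontal line that meets $[\omega]$. On this line, the length of $H(\Lambda^u\cap[\omega])$ is the limit, as $j'\to\infty$, of the integral of $D_{j'}$ over the subcylinders of level $j'$.

The horizontal length of these subcylinders tends to $0$. The function $\sum_lc_lq_l(y_l)\beta(x_l)$ is integrable on the line, because $\int D_{j'}\,dx=2$. So only the last term of $D_{j'}$ contributes to the limit, which is
$$\frac1{10}\lim_{j'\to\infty}\sum_{\omega'}W_{j'}\,h_{j'}(y_{j'}),$$
where $\omega'$ runs over these subcylinders. The sum is non-increasing in $j'$, because $q_l\ge0$. It is at least $\frac12W_j\rho(y_j)$, by (a), (c) and $P\rho=w\rho$. So the length lies between $\frac1{20}W_j\rho(y_j)$ and $\frac12W_j$.

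Now integrate over $y$. The function $w$ is H\"older, $B$ is expanding and $\int\rho>0$. So, up to factors bounded independently of $\omega$,
$$\Leb\big(H(\Lambda^u\cap[\omega])\big)\asymp\prod_{l<j}J(y_l)^{-1},\qquad J=\tfrac12\,a\,w\det B ,$$
where the product is evaluated at any point of $\Lambda^u\cap[\omega]$.

In particular $\Leb(\Gamma)>0$. By \cite[Chapter 1]{Bow75}, the H\"older potential $-\log J$ has pressure zero, its Gibbs state $\nu$ is equivalent to $\Leb|_\Gamma$, and $h_\nu=\int\log J\,d\nu$. Finally, $\det DF\circ H=a\kappa_\infty\det B$ on $\Lambda^u$. By invariance of $\nu$, the series for $\int\log\kappa_\infty\,d\nu$ telescopes to $\int\log(w/2)\,d\nu$. Hence $h_\nu=\int\log|\det DF|\,d\nu$.
\end{proof}

\subsection{The proof of Theorem~\ref{fatten}}

We shall make at most $2d$ perturbations. Each has size at most $\varepsilon_0$, where $\varepsilon_0$ is so small that the final diffeomorphism is $\varepsilon$-close to $f$ and all derivatives along the way are bounded by $3A$. Choose $\gamma<\min(1,\lambda)/10$ so that $C\gamma<\varepsilon_0/2$, for the constants $C$ of Lemmas~\ref{spread} and~\ref{lower}.

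Define numbers $\eta_r'$ and $\eta_r$ for $r=d,d-1,\dots,1$. Start with $\eta_d'=\gamma/100d$. Let $\eta_r$ be given by Proposition~\ref{cover} for $\lambda/2$, $\varepsilon_0$ and $\eta'_r$, and put $\eta'_{r-1}=\min(\eta_r,\eta_r')/2$. We prove the theorem with $\eta=\eta_1$.

\smallskip
\emph{Creating a gap.}
Put $\mu_1=\mu$. Suppose that $\mu_r$ is an ergodic hyperbolic measure in $V$ with defect less than $\eta_r$. Proposition~\ref{cover} gives an $e^{\eta'_rn}$-covering tower. If $\chi_1-\chi_2\ge\gamma/2$, we stop. Otherwise Lemma~\ref{lower} gives a hyperbolic measure $\mu_{r+1}$ in $V$, in which $\chi_2$ has been lowered by $\gamma$. For $n$ large its defect is at most $\eta_r'+(\log4)/n<\eta_{r+1}$.

Apart from these lowerings, each exponent moves by at most $\gamma/100$ in total. So the top exponent stays above $\lambda/2$, and an exponent that has been lowered never again comes within $\gamma/2$ of the top one. Hence the process stops at some $r\le d$.

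We now have $K$-covering towers in $V$, in a fixed chart and of arbitrarily large height $n$, with
$$K=e^{\gamma n/100},\qquad\chi_1-\chi_2\ge\gamma/2,\qquad\chi_1\ge\lambda/2 .$$
For $n$ large, Proposition~\ref{fat} applies. Let $\varphi$ be the map it provides.

\smallskip
\emph{Realizing $\varphi$.}
For $m\ge0$, let $\varphi^{(m)}$ be $T_\omega^{-1}\varphi T_\omega$ on each cylinder $[\omega]$ of level $m$, and the identity elsewhere. Put $F_m=T\circ\varphi^{(m)}$. Then
$$F_{m+1}=\varphi^{(m)}\circ T=\varphi^{(m)}\circ F_m\circ(\varphi^{(m)})^{-1}.$$
So $F_m$ is conjugate to $F$ by a $C^1$ diffeomorphism of $Q^u$, and has the properties listed for $F$ in Proposition~\ref{fat}. The $x$-derivative of $\varphi^{(m)}$ satisfies the same bounds as that of $\varphi$. Its displacement is $O(a^{-m})$, and the $y$-derivative of the displacement is $O((\|B\|/a)^m)$.

Multiply this displacement by a bump function of the stable coordinates, equal to $1$ on $\frac12Q^s$. For $m$ large, the resulting functions $\xi_i$ satisfy the hypotheses of Lemma~\ref{spread}, with $j=1$ and with $8K$ in place of $K$. Apply that lemma with $m_i=e_1$. The size of the perturbation is at most
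$$C\frac{\log(8K)}n+8C_2Ke^{-\gamma n/6},$$
which is less than $\varepsilon_0$ for $n$ large. We obtain a $C^1$ diffeomorphism $g$ whose return map on $R_i^u\times\frac12Q^s$ is
$$(u,z)\longmapsto\big(F_m(u),\ T_i^s(z)\big),$$
where $T_i^s$ is the stable part of $T_i$.

\smallskip
\emph{The measure.}
The contractions $T_i^s$ send $Q^s$ onto disjoint subsets of $\frac14Q^s$. So the maximal invariant set of the return map is hyperbolic, locally maximal and conjugate to the two-sided full shift. Its orbit under $g$ is a horseshoe in $V$.

Let $\Gamma_m$ be the repeller of $F_m$. The two-sided Gibbs state associated with $\nu$ gives an ergodic measure $\mu_*$ of $g$ on this horseshoe. The local unstable manifolds are the slices $\{z=\text{const}\}$. The conditional measures of a Gibbs state on these slices are equivalent to $\nu$, hence to $\Leb|_{\Gamma_m}$. So they are absolutely continuous. The entropy identity in Proposition~\ref{fat} and Abramov's formula give $h_{\mu_*}(g)=\sum\lambda_i^+(\mu_*)>0$.

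Finally, Lebesgue almost every $u\in\Gamma_m$ has a forward itinerary that is generic for $\nu$. For such $u$ and every $z\in\frac12Q^s$, the empirical measures of $(u,z)$ converge to $\mu_*$. The set $\Gamma_m\times\frac12Q^s$ has positive volume, so $\mu_*$ is physical. This proves Theorem~\ref{fatten}. \qed

\appendix

\section{The adapted metric}\label{App:metric}

\begin{proof}[Proof of Lemma~\ref{metric}]
Let $A_0$ bound $\|Df^{\pm1}\|$ in the given metric. A \emph{chain} is a finite, possibly empty, sequence $\mathbf t=(t_1,\dots,t_m)$ of integers in $[1,N]$. For $x\in\overline U$, put $x_0=x$, $x_i=f^{t_i}x_{i-1}$, and
$$a_{\mathbf t}(x)=\sum_{i=1}^m\Big(\log\|Df^{t_i}(x_{i-1})\|-\tfrac52\lambda t_i\Big).$$

We claim that $a_{\mathbf t}>0$ on $\overline U$ once $n=\sum t_i$ is large. Otherwise there are chains and points with $a_{\mathbf t}(x)\le0$ and $n\to\infty$. Fix $p>N$. The number $\log\|Df^p(f^jx)\|$ is at most $2N\log A_0$ plus the sum of the terms $\log\|Df^{t_i}(x_{i-1})\|$ over the blocks contained in $[j,j+p]$. Away from the two ends, the $i$-th block lies in $p-t_i+1$ such windows. Summing over $j$ gives
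$$\frac1n\sum_{j<n}\log\|Df^p(f^jx)\|\le\tfrac52\lambda p+3N\log A_0+O(p^2/n).$$
A limit of the empirical measures is therefore an invariant measure in $U$ whose integrated top exponent is at most $\frac52\lambda$. This contradicts the hypothesis.

So $\psi=\min_{\mathbf t}a_{\mathbf t}$ is the minimum of finitely many continuous functions on $\overline U$. Adding a first block to a chain gives
$$\psi(x)\le\log\|Df^t(x)\|-\tfrac52\lambda t+\psi(f^tx)\qquad(1\le t\le N).$$
Shortening the first block by one step gives $\psi(fx)\le\psi(x)+\log A_0+\frac52\lambda$. Thus $|\psi\circ f-\psi|$ is bounded independently of $N$. Let $\widetilde\psi$ be a smooth function on $M$ that is $\lambda/4$-close to $\psi$ on $\overline U$. The norm $e^{\widetilde\psi}|\cdot|$ has the required properties.
\end{proof}

\section{The proof of the median lemma}\label{App:median}

The argument is the method of vanishing discount from the theory of games, applied to an operator of the kind introduced by Shapley \cite{Sha53}.

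\begin{proof}[Proof of Lemma~\ref{median}]
For a bounded random variable $X$, let $\operatorname{med}X=\sup\{t:\mathbb P(X\ge t)\ge1/2\}$. Both events $X\ge\operatorname{med}X$ and $X\le\operatorname{med}X$ have probability at least $1/2$. The median is monotone and commutes with adding constants. So for $0<\beta<1$ the contraction principle gives a function $\Psi_\beta$ on $S$ with
$$\Psi_\beta(s)=\operatorname{med}\big(w_s+\beta\,\Psi_\beta\circ n_s\big).$$
Put $V_\beta=(1-\beta)\Psi_\beta$ and $W=\max_s\sup|w_s|$. Then $|V_\beta|\le W$. Along a sequence $\beta\to1$, the functions $V_\beta$ converge to a function $V$.

On a subset of $E_s$ of probability at least $1/2$ we have $w_s+\beta\Psi_\beta\circ n_s\ge\Psi_\beta(s)$. On this subset,
$$w_s+\Psi_\beta\circ n_s-\Psi_\beta(s)\ge V_\beta\circ n_s,\qquad V_\beta\circ n_s\ge V_\beta(s)-2(1-\beta)W .$$
Since $S$ is finite, the second inequality gives $V\circ n_s\ge V(s)$ when $\beta$ is far enough along the sequence. So if $S'=\{V\ge0\}$ is non-empty, the lemma holds with $\sigma=+1$ and $\Psi=\Psi_\beta$.

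Otherwise $V_\beta<0$ on $S$ for $\beta$ far enough along the sequence. On a subset of $E_s$ of probability at least $1/2$ we then have $w_s+\Psi_\beta\circ n_s-\Psi_\beta(s)\le V_\beta\circ n_s<0$. The lemma holds with $S'=S$, $\sigma=-1$ and $\Psi=-\Psi_\beta$.
\end{proof}

\end{document}
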